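# The smooth closing lemma for Hamiltonian flows with two degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the $C^\infty$ closing lemma at every compact regular energy level in a symplectic four-manifold on which the symplectic class is rational. No contact or stability hypothesis is needed. In particular, a $C^\infty$-generic proper Hamiltonian on $\mathbb R^4$ has dense periodic orbits. We also prove that a generic nowhere vanishing divergence-free vector field on any closed three-manifold has equidistributed periodic orbits. Following Irie, we detect local perturbations by a Weyl law. The invariants are min-max values of a truncated Seiberg–Witten functional, and they recover the helicity.

## 1. Introduction

A *Hamiltonian structure* on a closed connected oriented three-manifold $Y$ is a nowhere zero closed 2-form $\omega$. Its orbits are those of the divergence-free field $X$ with $\iota_X\mathrm{vol}=\omega$. Every cooriented hypersurface in a symplectic four-manifold carries such a structure.

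We call $\omega$ *rational* if $[\omega]$ is a real multiple of a rational class. Exact forms are rational. The closed orbits are *equidistributed* if there are finite positive combinations $c_j$ of closed orbits with $\int_{c_j}\xi\to\int_Y\xi\wedge\omega$ for every 1-form $\xi$. This implies that they are dense.

### Previous results

The $C^\infty$ closing problem goes back to Poincaré and is the subject of Smale's tenth problem. Pugh and Robinson [PR] proved the conservative closing lemma in the $C^1$ topology on vector fields. Herman [He] showed that the $C^\infty$ version fails for certain irrational symplectic forms on $T^4$. For three-dimensional flows, the known $C^\infty$ results are as follows.

* Irie [I1, I2] proved generic density and equidistribution for Reeb flows, using the Weyl law of [CGHR].
* Area-preserving surface maps, and so flows with a global cross section, were treated in [AI, CGPZ, EH, CGPPZ, P1].
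* Cardona, Edtmair and Prasad [CEP] proved in September 2026 that every rational *stable* hypersurface is approximated by hypersurfaces near which equidistribution is generic. They also approximated *geodesible* volume-preserving fields by fields with equidistributed orbits.

Stability is not a generic property [Ca]. The closing property for general hypersurfaces, formulated by Fish and Hofer [FH], has to my knowledge remained open even in $\mathbb R^4$. There, Prasad [P2] proved that proper compact invariant sets are dense in each compact regular level, and that generically almost every such level has infinitely many closed orbits.

### New results

In Theorems A and C, $(M,\Omega)$ is any symplectic four-manifold and $H\in C^\infty(M)$. Also, $Y$ is a compact component of a level set of $H$, with $dH\ne0$ along $Y$ and $\Omega|_Y$ rational.

**Theorem A (closing lemma).** *For every $x\in Y$ and every neighbourhood $\mathcal N$ of $x$ in $M$, there are Hamiltonians $H_j\to H$ in $C^\infty$, equal to $H$ outside $\mathcal N$, such that $x$ lies on a nonconstant periodic orbit of $H_j$.*

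**Theorem B (generic density and equidistribution).**

1. *If $[\Omega]$ is a real multiple of a rational class, then periodic orbits are dense in $M$ for a residual set of proper Hamiltonians, in the Whitney $C^\infty$ topology.*
2. *In any symplectic four-manifold, a $C^\infty$-generic closed connected cooriented rational hypersurface has equidistributed closed orbits.*
3. *On any closed connected three-manifold with a volume form, a $C^\infty$-generic nowhere vanishing divergence-free field has equidistributed closed orbits. The same holds within each rational flux class.*

**Theorem C (almost existence).** *Almost every level of $H$ near $Y$ carries a periodic orbit.*

Herman's example shows that rationality cannot be dropped from A, B(1), B(2) or C. Theorem B(2) gives the Fish–Hofer closing property for all rational Hamiltonian structures in dimension three. Almost existence was known in $\mathbb R^{2n}$ [HZ, St] and under various global hypotheses on $M$; see [FH, P2]. Theorem C needs no such hypothesis. We do not treat divergence-free fields with zeros.

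All three theorems follow from the next one.

**Theorem D.** *Let $\omega_*$ be a rational closed 2-form on $Y$. Let $\eta$ be a 1-form, and $\theta_t$ a smooth family of 1-forms over a compact interval $I$ of positive length. Put*
$$\omega_{t,s}=\omega_*+d\theta_t+s\,d\eta,\qquad \lambda_t=\partial_t\theta_t ,$$
*and assume that $\lambda_t\wedge\omega_{t,s}>0$ for all $(t,s)\in I\times[0,1]$.*

*(a) If $\int_Y\eta\wedge(2\omega_{t_0,0}+d\eta)>0$ for some interior point $t_0\in I$, then some $\omega_{t,s}$ has a closed orbit $\gamma$ with $\int_\gamma\eta>0$.*

*(b) For almost every $t$, the form $\omega_{t,0}$ has a closed orbit.*

### Method

Irie's idea [I1] is that spectral invariants cannot respond to a perturbation that no closed orbit sees, while a Weyl law forces them to respond. In our setting ECH is not available. We use instead Taubes's Seiberg–Witten equations with large parameter $r$ [T1, T2], and min-max values as in [CGHR, Su, CGPZ].

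Without stability, nothing bounds the length of the vortex lines of a solution, so solutions need not converge to closed orbits. Two new steps deal with this.

* The length is the $t$-derivative of the min-max value, and it bounds the $r$-derivative up to an integrable factor. So increasing $r$ costs only a small shift in $t$. This gives a Weyl law that is uniform in $r$.
* We insert $\eta$ into the functional through a *bounded nonlinear* function. The Weyl law survives. The effect of long solutions is then outweighed by another small shift in $t$.

These uses of $t$ are related to the monotonicity arguments of [HZ, St]. We take monopole Floer theory from [KM]; the facts needed are listed in §3.2.

## 2. Solutions of the Seiberg–Witten equations

### 2.1 Normalisations

After scaling, or absorbing a primitive into $\theta_t$, we are in one of two cases:

* the *exact case*, $\omega_*=0$;
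* the *nonexact case*, where $[\omega_*]$ is a nonzero integral class.

Define the helicity
$$h(t,s)=\int_Y\theta\wedge(2\omega_*+d\theta),\qquad\theta=\theta_t+s\eta .$$
Then $\partial_th=2\int\lambda_t\wedge\omega_{t,s}>0$. The hypothesis of (a) says that $h(t_0,1)>h(t_0,0)$.

In the exact case we may assume that $h>0$ everywhere, for the following reasons. For (a), pick $s\in(0,1)$ with $\partial_sh(t_0,s)>0$ and $h(t_0,s)\neq0$. Restrict to a small rectangle around $(t_0,s)$, and rescale $\eta$ accordingly. For (b), take $\eta=0$ and work on compact intervals avoiding the at most one zero of $h$. If now $h<0$, reverse the orientation of $Y$ and replace $(\theta_t,\eta)$ by $(\theta_{-t}+\eta,-\eta)$. This preserves the hypotheses. It also preserves the conclusions, since orbits are reversed.

Fix a metric $g$ of volume one. Constants $c,C>0$ and $O(\cdot)$ depend only on these data, unless stated otherwise. **They do not depend on $r$, the spin$^c$ structure or the solution.**

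### 2.2 A priori estimates

We use the conventions of [KM]. For a real 1-form $b$, let $\mathrm{cl}(b)=-i\rho(b)$ be Hermitian Clifford multiplication. For a spin$^c$ connection $B$, let $D$ be its Dirac operator and put $F=\frac i2F_{B^t}$. This is a real closed 2-form in the class $\pi c_1$. Define a 2-form $Q(\psi)$ by $b\wedge Q(\psi)=\langle\mathrm{cl}(b)\psi,\psi\rangle\mathrm{vol}$.

A *solution* is a pair $(B,\psi)$ satisfying
$$F=r(\omega-Q(\psi)),\qquad D\psi=0 \tag{1}$$
for some $r\ge1$ and some $\omega=\omega_{t,s}$. Put $v=|\omega|\ge c$. Write $\psi=\alpha+\beta$ according to the eigenbundles $S_\pm$ of $\mathrm{cl}(*\omega)$, whose eigenvalues are $\pm v$. The estimates below are variants of those in [T1, T2].

The Weitzenböck formula gives
$$\nabla^*\nabla\psi+r\big(|\psi|^2-\mathrm{cl}(*\omega)\big)\psi+\tfrac14\mathrm{scal}\,\psi=0. \tag{2}$$
Hence $\frac12d^*d|\psi|^2+|\nabla\psi|^2+r|\psi|^2(|\psi|^2-v)\le C|\psi|^2$. Evaluating at a positive maximum of $|\psi|^2-v$ shows that
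$$|\psi|^2\le v+C/r .$$
So $\psi$ and $F$ are bounded in the metric $rg$. Elliptic bootstrapping in local Coulomb gauges bounds all their covariant derivatives in that metric. In the metric $g$, we get in particular $|F|\le Cr$ and $|\nabla\psi|\le C\sqrt r$.

Choose a constant $C_0$ so that $\mu:=r(1-|\psi|^2/v)+C_0\ge1$ for all solutions. Define
$$m=\int_Y\mu\,\mathrm{vol}\ge1,\qquad V=F-\mu\omega,\qquad E=\int_Y\lambda_t\wedge F,\qquad y=\int_Y\eta\wedge F .$$

**Lemma 1.** *Every solution satisfies*
$$\|\nabla\psi\|_2+r\|\beta\|_2+\|V\|_2\le C\sqrt m,\qquad \|F\|_1\le Cm,\qquad E\ge cm-C .$$

*Proof.* Pairing (2) with $\psi$ gives $\|\nabla\psi\|_2^2\le r\int|\psi|^2(v-|\psi|^2)+C\le Cm$. Projecting (2) to $S_-$ gives
$$\nabla^*\nabla\beta+r(|\psi|^2+v)\beta=O(|\nabla\psi|+|\psi|).$$
Pairing this with $\beta$ gives $r\|\beta\|_2\le C\sqrt m$. Since $Q(\psi)=|\psi|^2\omega/v+O(|\beta|)$, we have $|V|\le C(1+r|\beta|)$. The last two claims follow from $F=\mu\omega+V$ and $\lambda_t\wedge\omega\ge c\,\mathrm{vol}$. ∎

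### 2.3 Solutions with bounded $m$

The next lemma is a form of Taubes's compactness theorem. We give a direct proof.

**Lemma 2.** *Consider solutions with $r_j\to\infty$, forms $\omega_j\to\omega$ in our family, and $m_j\to m_\infty<\infty$. After passing to a subsequence, there are finitely many closed orbits $\gamma_i$ of $\omega$, possibly none, and weights $w_i\ge0$, such that for every 1-form $\xi$*
$$\Big|\lim_j\int_Y\xi\wedge F_j-\sum_iw_i\int_{\gamma_i}\xi\Big|\le C\sqrt{m_\infty}\,\|\xi\|_{C^1}.$$

*Proof.* Pass to a subsequence such that $\mu_j\mathrm{vol}$ converges weakly to a measure $\mu_\infty$ and $V_j$ converges weakly in $L^2$. Then $F_j$ converges to a closed current $F_\infty$. We may also assume that the sets $Z_j=\{|\alpha_j|^2\le v_j/2\}$ converge in the Hausdorff sense to a set $Z$, possibly empty.

The bound $|\nabla\beta_j|\le C\sqrt{r_j}$ and Lemma 1 give
$$\|\beta_j\|_\infty^5\le Cr_j^{3/2}\|\beta_j\|_2^2\to0.$$
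So, for large $j$, we have $\mu_j\ge r_j/4$ on the ball of radius $cr_j^{-1/2}$ about any point of $Z_j$.

*Step 1: $Z$ lies in finitely many closed orbits.* Let $x_j\in Z_j$ converge to $x$. Suppose the orbit of $\omega$ from $x$ is an embedded arc $\gamma$ over the time interval $[0,T]$. Flow a small transverse disc centred at $x_j$ along the field $X_j$ of $\omega_j$. This gives embedded tubes, with disc coordinate $w$ and time coordinate $z\in[-\varepsilon,T]$, which converge smoothly as $j\to\infty$. In these coordinates $\omega_j$ is an area form on the disc, and $\mathrm{vol}=dz\wedge\omega_j$.

Take a logarithmic cutoff $\varphi_j(w)\in[0,1]$, equal to $1$ for $|w|\le r_j^{-1/2}$ and to $0$ for $|w|\ge r_j^{-1/3}$, with $\|d\varphi_j\|_2\to0$. Let $J_j(z)$ be the integral of $\varphi_jF_j$ over the disc at time $z$. We have $dF_j=0$ and $d\varphi_j\wedge\omega_j=0$. So Stokes' theorem gives
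$$|J_j(z)-J_j(z')|\le C_T\|d\varphi_j\|_2\|V_j\|_2\to0 .$$

Average $J_j$ over $|z|\le r_j^{-1/2}$. The term $\mu_j\omega_j$ contributes at least a constant $c$, independent of $T$. By Cauchy–Schwarz, $V_j$ contributes $O(r_j^{-1/12}\|V_j\|_2)$. Thus $J_j\ge c-o(1)$ on $[0,T]$.

Integrating in $z$ gives $\int\varphi_j\mu_j\,\mathrm{vol}\ge cT-o(1)$ over that part of the tube. The supports shrink to $\gamma$, so $\mu_\infty(\gamma)\ge cT$. Since $\mu_\infty$ is finite, every orbit meeting $Z$ is closed, and their periods have finite sum. Periods are bounded below, so these orbits form a finite link $\Gamma$.

*Step 2: the limit current.* The connection induced on $S_+$ has curvature $-i(F_j+K_j)$. Here $K_j$ is a closed form depending only on $g$ and $\omega_j$, and $K_j\to K$ with $|K|\le C$.

Off $Z_j$, write the covariant derivative of $\alpha_j$ in $S_+$ as $(d\log|\alpha_j|-ib_j)\alpha_j$. Then $F_j+K_j=db_j$ there. Extend $b_j$ by zero. By Lemma 1, a subsequence converges weakly in $L^2$ to some $b$ with $\|b\|_2\le C\sqrt{m_\infty}$. For $\xi$ supported off $\Gamma$, we obtain
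$$F_\infty(\xi)=\int_Y(d\xi\wedge b-\xi\wedge K).$$

Take logarithmic cutoffs $\zeta$, equal to $1$ near $\Gamma$, with supports shrinking to $\Gamma$ and $\|d\zeta\|_2\to0$. Split an arbitrary $\xi$ as $\zeta\xi+(1-\zeta)\xi$. In the limit,
$$F_\infty(\xi)=\int_\Gamma\xi(X)\,d\mu_\infty+\int_Y(d\xi\wedge b-\xi\wedge K).$$
For exact $\xi$, the left side and the last integral vanish. So $\mu_\infty|_\Gamma$ is invariant under the flow, and the first term equals $\sum w_i\int_{\gamma_i}\xi$ with $w_i\geq0$. The last integral obeys the stated bound. ∎

## 3. Spectral invariants

### 3.1 The functional

Fix a spin structure. In the exact case, use it together with a base connection $B_0$ having $F=0$. In the nonexact case, twist it by the $N$-th power of a line bundle with Chern class $[\omega_*]$. Put $n=2\pi N$, and choose $B_0$ with $F=n\omega_*$. In the exact case the large number $n$ is chosen in §3.2.

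Write $B=B_0-ia$ and $\Psi=\sqrt{2r}\,\psi$. In both cases $F=n\omega_*+da$. Put
$$\mathrm{cs}(a)=n\int a\wedge\omega_*+\frac12\int a\wedge da .$$

Set $r_1=n^{3/2}$. Choose $\Lambda=Cr_1$ so that $|y|\le\Lambda$ for all solutions with $r=r_1$. Fix a smooth function $G:\mathbb R\to\mathbb R$ with
$$0\le G'\le1,\qquad G(y)=y\ \text{ for }|y|\le\Lambda,\qquad G'(y)=0\ \text{ for }|y|\ge2\Lambda .$$

Our parameters are $p=(r,t,s,s')$, where $t\in I$, $s,s'\ge0$ and $s+s'\le1$. We require $r\ge1$ in the exact case and $r>n$ in the nonexact case. This is a convex set. Define
$$\Phi_p=\int a\wedge\omega_*+\int\theta_t\wedge F+s\,y+s'G(y),\qquad
\mathcal L_p=\mathrm{cs}+\frac12\int\langle D\Psi,\Psi\rangle-r\Phi_p .$$
The critical points of $\mathcal L_p$ solve (1) with $\omega=\omega_{t,\,s+s'G'(y)}$. **This form belongs to our family**, so §2 applies to them.

We work modulo the gauge transformations whose class has zero cup product with $[\omega_*]$. These preserve $\mathcal L_p$ and spectral flow. In the nonexact case, the remaining deck group is $\mathbb Z$. Its generator shifts degrees by the divisibility of $c_1$, which is $O(n)$. It shifts $\mathcal L_p$ by a constant multiple of $r-n$.

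In the terminology of [KM, §29], $r=n$ is the balanced perturbation, and $r>n$ is negatively monotone. In the latter case there are no reducible critical points.

Suppose $s'=0$, and that we are either in the exact case or at $r=n$. Reducible critical points then have $da=r\,d(\theta_t+s\eta)$, and substitution gives their value:
$$\mathcal L_p=-\tfrac12r^2h(t,s). \tag{3}$$

Let $\deg x$ be the degree assigned to a configuration $x$ by the spectral flow of its extended Hessian from a fixed operator. Any convention for zero eigenvalues will do.

**Lemma 3.** *There is a number $\kappa_0$, independent of $p$ and $G$, such that every critical point $x$ satisfies*
$$|\mathrm{cs}(x)+2\pi^2\deg x-\kappa_0|+\dim\ker\mathrm{Hess}_x\le Cr^{3/2}.$$

*Proof.* Estimates of this kind are due to Taubes [T1]. We use the eta invariant bound of Cheeger and Gromov [CG].

Let $\tilde D=r^{-1/2}D$. By §2.2, this is a Dirac operator with uniformly bounded geometry on a manifold of volume $r^{3/2}$. Hence $\operatorname{Tr}e^{-\tilde D^2}\le Cr^{3/2}$. Its eta invariant is
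$$\pi^{-1/2}\int_0^\infty\tau^{-1/2}\operatorname{Tr}(\tilde De^{-\tau\tilde D^2})\,d\tau .$$
The part with $\tau\ge1$ is bounded by $\operatorname{Tr}e^{-\tilde D^2}$. For $\tau\le1$, the pointwise trace is $O(\tau^{1/2})$ by [BF, Theorem 2.4], uniformly by bounded geometry. So the eta invariant is $O(r^{3/2})$.

Let $\mathcal S$ be the fixed elliptic operator on $\Omega^0\oplus\Omega^1$ built from $*d$, $d$ and $d^*$. The extended Hessian differs from $\mathcal S\oplus D$ by an operator of norm $O(\sqrt r)$, and by an operator of rank at most one coming from $G''$. By the heat trace bound, $\mathcal S\oplus D$ has $O(r^{3/2})$ eigenvalues of size $O(\sqrt r)$. This bounds the kernel. It also lets us replace the Hessian by $\mathcal S\oplus D$, changing the degree by $O(r^{3/2})$.

For that operator, the Atiyah–Patodi–Singer theorem [APS] gives the drop in degree from the base point to $x$. It is
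$$\frac1{4\pi^2}\int_{[0,1]\times Y}F\wedge F=\frac{\mathrm{cs}(x)}{2\pi^2},$$
plus eta and kernel terms at the two ends. Absorb the terms at the base point into $\kappa_0$. ∎

### 3.2 Input from monopole Floer theory

Coefficients are $\mathbb Z/2$. The term $G(y)$ is a cylinder function in the sense of [KM, §11], except that $G'$ rather than $G$ has compact support. Tameness concerns only its gradient $G'(y)*d\eta$, so the proof of [KM, Theorem 11.1.2] shows that it is a tame perturbation.

We add a further small perturbation $f$ from a large Banach space as in [KM, §11.6]. We take the norm of this space to dominate $\sup|f|$. We use the following facts.

**(F1)** [KM, §§12–16, 22–25, 29–30.] For generic $f$, the functional $\mathcal L_p+f$ has a Floer complex $\hat C_*$. Its generators are the irreducible critical points $x$, in degree $\deg x$, and the boundary-unstable points over reducible critical points $x$, in degrees at most $\deg x+O(1)$.

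The differential, the map $U$, and the map to the reducible complex $\bar C_*$ count possibly broken downward gradient trajectories. So they do not increase $\mathcal L_p+f$. Critical points, and trajectories of bounded energy, satisfy the usual compactness theorems. Deck transformations shift the degree, so generators of a fixed degree stay in a compact set when the parameters are bounded.

**(F2)** In the exact case there are classes in $\widehat{HM}_k$, for arbitrarily negative $k$, with nonzero image in $\overline{HM}$. Indeed, $\overline{HM}$ is nonzero and periodic [KM, §35.1], while the third group in the exact triangle vanishes in very negative degrees.

**(F3)** In the nonexact case, for large $N$, the negatively monotone Floer group is nonzero, and some positive power of $U$ acts on it as a deck transformation.

To see this, pass to the quotient by the deck group. By [KM, Theorem 31.5.1], the group is the balanced group $\widehat{HM}_*(Y,\mathfrak s,c_b)$. The balanced "to" group equals the unperturbed one [KM, §31.1], which vanishes for all but finitely many $\mathfrak s$ [KM, Proposition 3.1.1]. So for large $N$ our group is $\overline{HM}_*(Y,\mathfrak s,c_b)$ as a $U$-module; compare [LT, Corollary 1.5]. For every $Y$ and non-torsion $\mathfrak s$, this module is nonzero and is annihilated by $(1-U^e)^{b_1(Y)+1}$, where $2e$ is the divisibility of $c_1(\mathfrak s)$ [CGPZ; CGPPZ, §2.1]. Over $\mathbb Z/2$, it follows that $U$ has finite order on it.

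Choose a nonzero class $\sigma$ of degree $k$, at a parameter with $s'=0$, and put $\kappa=\kappa_0-2\pi^2k$.

* In the exact case, take $\sigma$ as in (F2) and define $n$ by $\kappa=n^2/2$.
* In the nonexact case, apply a deck transformation to arrange $|\kappa|\le Cn$.

In both cases $n$ can be arbitrarily large.

### 3.3 Min-max values and their derivatives

For generic $f$, let $\ell_\sigma(p,f)$ be the minimum, over cycles representing $\sigma$, of the largest value of $\mathcal L_p+f$ on a generator of the cycle.

**Lemma 4.** *Continuation identifies the Floer groups for all $(p,f)$, compatibly with $U$ and the map to $\overline{HM}$. The function $\ell_\sigma$ extends to all small $f$, is locally Lipschitz in $p$, and satisfies $|\ell_\sigma(p,f)-\ell_\sigma(p,f')|\le\sup|f-f'|$.*

*Proof.* The last estimate is the usual energy inequality for the linear interpolation from $f$ to $f'$. To vary $p$, we need an energy bound for continuation trajectories. We obtain it as in Rabinowitz Floer theory [CF]. In this proof, constants may depend on $n$ and on a compact set of parameters.

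The Weitzenböck formula gives
$$\|F+\tfrac12Q(\Psi)\|_2^2+\|D\Psi\|_2^2=\|F\|_2^2+\|\nabla\Psi\|_2^2+\tfrac14\|\Psi\|_4^4+\tfrac14\int\mathrm{scal}\,|\Psi|^2 .$$
The perturbation terms in the gradient of $\mathcal L=\mathcal L_p+f$ have $L^2$ norm $O(1+\|\Psi\|_2)$. So every configuration satisfies
$$\|F\|_2^2+\|D\Psi\|_2^2+\|\Psi\|_4^4\le C(1+\|\operatorname{grad}\mathcal L\|_2^2).$$
This controls every term of $\mathcal L$ and $\partial_p\mathcal L$ except $\int a\wedge\omega_*$. In the nonexact case that term occurs in $\mathcal L$ with coefficient $n-r\neq0$. Therefore
$$|\partial_p\mathcal L|\le C\big(1+|\mathcal L|+\|\operatorname{grad}\mathcal L\|_2^2\big). \tag{4}$$

Let $p(z)$ move with speed at most $\varepsilon$ for $z\in[0,1]$, and be constant elsewhere. Consider a continuation trajectory with limiting values $L_\pm$, and let $\Delta=\int|\partial_p\mathcal L\cdot\dot p|\,dz$ along it. Its energy, and $|\mathcal L|$ along it, are at most $|L_-|+|L_+|+\Delta$. By (4),
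$$\Delta\le C\varepsilon(1+|L_-|+|L_+|+\Delta).$$
For small $\varepsilon$ this gives $\Delta\le C\varepsilon(1+|L_-|+|L_+|)$.

With this bound, the continuation maps and chain homotopies of [KM] are defined between nearby parameters. They give isomorphisms, and these are consistent because the parameter set is convex. In degree $k$ the values $L_\pm$ are bounded, so $L_+\le L_-+C\varepsilon$. This is the Lipschitz estimate. ∎

A *carrier* at $(p,f)$ is a critical point with value $\ell_\sigma(p,f)$ that is a limit of critical points underlying degree $k$ generators, for generic data tending to $(p,f)$. By compactness, carriers exist. Moreover, any sequence of carriers at convergent data has a subsequence converging to a carrier.

Define
$$u(p)=\frac{\kappa-\ell_\sigma(p,0)}r,\qquad \mathcal A_p=\frac{\kappa-\mathcal L_p}r .$$
Carriers are taken at $f=0$ unless stated otherwise. Lemma 3 and (F1) give
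$$\mathrm{cs}\le\kappa+Cr^{3/2}\ \text{ for all carriers},\qquad|\mathrm{cs}-\kappa|\le Cr^{3/2}\ \text{ for irreducible carriers}. \tag{5}$$
At a carrier we have $D\Psi=0$. Hence, differentiating at fixed $(a,\Psi)$,
$$u=\Phi_p+\frac{\kappa-\mathrm{cs}}r,\quad
\partial_r\mathcal A=\frac{\mathrm{cs}-\kappa}{r^2},\quad\partial_t\mathcal A=E,\quad\partial_s\mathcal A=y,\quad\partial_{s'}\mathcal A=G(y). \tag{6}$$

**Lemma 5.** *Let $p(\tau)$ be a smooth path. Suppose that $u(p(\tau))$ is differentiable at $\tau_0$ and that all carriers at $p(\tau_0)$ are irreducible. Then the derivative lies between the minimum and the maximum of $\partial_\tau\mathcal A_{p(\tau)}$ over these carriers.*

*Proof.* Let $b$ be the maximum, and let $\varepsilon>0$. Define $u_f$ and $\mathcal A_f$ using $\mathcal L_p+f$. By compactness, there is an interval $J$ around $\tau_0$ such that, for small $f$, all carriers over $J$ are irreducible and satisfy $\partial_\tau\mathcal A_f\le b+\varepsilon$.

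For generic $f$, the irreducible critical points over $J$ form a one-manifold, by the transversality argument of [KM, §12]. By Sard's theorem, they are all nondegenerate for almost every $\tau$. Take such a $\tau$ at which $u_f$ is differentiable.

Carriers at $\tau_j\to\tau$ have a subsequence converging to a carrier $x$. This subsequence eventually lies on the smooth branch of critical points through $x$. Therefore $u_f'(\tau)=\partial_\tau\mathcal A_f(x)\le b+\varepsilon$.

Integrate over subintervals of $J$, let $f\to0$, and then let $\varepsilon\to0$. The lower bound is proved in the same way. ∎

## 4. A Weyl law uniform in $r$

Put $W=\sqrt h$ in the exact case and $W=h/2$ in the nonexact case. Fix a compact interval $I'$ in the interior of $I$.

**Proposition 6.** *For large $n$, all carriers with $r\ge r_1$ are irreducible, and*
$$u(r,t,0,s)=nW(t,s)+O(n^{13/16})$$
*uniformly in $r\ge r_1$, $t\in I'$ and $s\in[0,1]$.*

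*Proof.* Reducibles occur only in the exact case, and there they have $\mathrm{cs}\ge cr^2$. For $r\ge n^{3/2}$ and large $n$, this contradicts (5).

We first prove, for all $t\in I$, that
$$u(r_1,t,s,0)=nW(t,s)+O(n^{3/4}). \tag{7}$$
Fix $t$ and $s$, set $s'=0$, and regard $u$ as a function of $r$. By (5), (6) and Lemma 5,
$$|u'(r)|\le Cr^{-1/2} \tag{8}$$
almost everywhere on any interval without reducible carriers.

*Step 1: proof of (7) in the exact case.* The class $\sigma$ has nonzero image in $\overline{HM}$. So (F1) and (3) give $\ell_\sigma\ge-r^2h/2$, that is,
$$u(r)\le b(r):=\frac{n^2}{2r}+\frac{rh}2 .$$
Equality holds whenever there is a reducible carrier. The minimum of $b$ is $n\sqrt h$, attained at $r=n/\sqrt h$.

By (5), a reducible carrier requires $r^2h\le n^2+Cr^{3/2}$. This forces $r<r_+:=n/\sqrt h+C\sqrt n$. Thus (8) gives
$$u(r_1)\le b(r_+)+C\sqrt{r_1}=n\sqrt h+O(n^{3/4}).$$

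At $r=1$, the function $\mathrm{cs}$ is bounded on solutions. So for large $n$, all carriers there are reducible, by (5). Let $r_-$ be the largest $r$ with a reducible carrier. Then
$$u(r_1)\ge b(r_-)-C\sqrt{r_1}\ge n\sqrt h-O(n^{3/4}).$$

*Step 2: proof of (7) in the nonexact case.* By (8) and $|\kappa|\le Cn$, it suffices to show that
$$\ell_\sigma\to L:=-n^2h/2\quad\text{as } r\downarrow n.$$
We use the periodicity of $U$, an idea from [EH].

Suppose instead that $|\ell_\sigma-L|\ge4\varepsilon$ along a sequence $\rho_j\downarrow n$ of values of $r$. Choose a generic $f$ with $\sup|f|<\varepsilon$, so small that at $r=n$ the reducible critical values lie within $\varepsilon$ of $L$. At $r=n$ there are then finitely many irreducible critical points modulo the full gauge group, all nondegenerate.

Choose $f_j\to f$ generic for $r=\rho_j$, and evaluate min-max values at $(\rho_j,f_j)$. For large $j$ we have $|\ell_\sigma-L|\ge2\varepsilon$.

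By (F3), some $U^P\sigma$ is a deck translate of $\sigma$. So $\ell_\sigma-\ell_{U^P\sigma}$ is a fixed multiple of $\rho_j-n$. Since $\ell_{U^P\sigma}\le\ell_{U\sigma}\le\ell_\sigma$, we get $\ell_\sigma-\ell_{U\sigma}\to0$.

Apply $U$ to an optimal cycle for $\sigma$. We obtain a trajectory counted by $U$, from a degree $k$ generator $x_j$ of value at most $\ell_\sigma$ to a generator of value at least $\ell_{U\sigma}$. Its energy tends to zero.

A subsequence of $x_j$ converges to a critical point $x$ at $(n,f)$, whose value differs from $L$ by at least $2\varepsilon$. So $x$ is irreducible and isolated. The trajectories converge to the constant trajectory at $x$. Otherwise, translating to the first exit from a small neighbourhood of $x$ would produce a second critical point nearby.

But $U$ counts trajectories in the zero set of a generic section of a line bundle over the irreducible configurations on a compact piece of the cylinder. We may choose these sections to converge to one that is nonzero at the finitely many constant irreducible trajectories. This is a contradiction, and (7) follows.

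*Step 3: inserting the truncation.* Along the path $(r_1,t,(1-\tau)s,\tau s)$, every critical point has $G(y)=y$. By (6) and Lemma 5, $u$ is constant on this path. So (7) also holds for $u(r_1,t,0,s)$.

*Step 4: a differential inequality.* We claim that every carrier with $r\ge r_1$ satisfies
$$|\partial_r\mathcal A|\le C_1r^{-9/8}\big(\partial_t\mathcal A+|u|+n\big). \tag{9}$$

In the nonexact case, pairing $F$ with a fixed closed 1-form shows that $n\le Cm$. So in both cases $\|da\|_1\le Cm$ and $\|da\|_\infty\le Cr$.

The coexact part of $a$ is obtained from $da$ by a kernel of size $O(\mathrm{dist}^{-2})$. Splitting the integral at distance $(m/r)^{1/3}$ bounds it pointwise by $Cr^{2/3}m^{1/3}$. As in [T1, T2], we get
$$\Big|\int a\wedge da\Big|\le Cr^{2/3}m^{4/3}. \tag{10}$$

The first identity in (6), together with (5) and $|G(y)|\le|y|$, gives
$$\Big|\int a\wedge\omega_*\Big|\le|u|+C\sqrt r+Cm.$$
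Since $|\kappa|\le Cn^2$ and $n\le r^{2/3}$, it follows that
$$|\mathrm{cs}-\kappa|\le Cr^{2/3}m^{4/3}+Cr^{2/3}(m+|u|+n).$$
We also have $|\mathrm{cs}-\kappa|\le Cr^{3/2}$, and
$$\min\big(r^{3/2},\,r^{2/3}m^{4/3}\big)\le(r^{3/2})^{1/4}(r^{2/3}m^{4/3})^{3/4}=r^{7/8}m .$$
Therefore $|\mathrm{cs}-\kappa|\le Cr^{7/8}(m+|u|+n)$; compare [T2, (4.5)]. For large $n$, inequality (9) now follows from (6) and $E\ge cm-C$.

*Step 5: trading $r$ for $t$.* Fix $R\ge r_1$ and $t\in I'$. For $r\in[r_1,R]$, put
$$t_\pm(r)=t\pm8C_1(r^{-1/8}-R^{-1/8}),\qquad u_\pm(r)=u(r,t_\pm(r),0,s).$$
We have $|t_\pm-t|\le8C_1n^{-3/16}$, so these paths stay in $I$ for large $n$. By Step 3,
$$u_\pm(r_1)=nW(t,s)+O(n^{13/16}).$$

Since $t_\pm'=\mp C_1r^{-9/8}$, Lemma 5 and (9) give, almost everywhere,
$$\pm u_\pm'\le C_1r^{-9/8}(|u_\pm|+n).$$
Now $\int_{r_1}^\infty r^{-9/8}dr=8n^{-3/16}$ and $u_\pm(r_1)=O(n)$. Dividing by $|u_\pm|+n$ and integrating yields
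$$u_+(R)\le u_+(r_1)+Cn^{13/16},\qquad u_-(R)\ge u_-(r_1)-Cn^{13/16}.$$
Both $u_\pm(R)$ equal $u(R,t,0,s)$, which proves the proposition. ∎

## 5. Proof of Theorem D

**(a)** Suppose that $\int_\gamma\eta\le0$ for every closed orbit $\gamma$ of every $\omega_{t,s}$. Choose $\delta>0$ such that $I'=[t_0-\delta,t_0]$ lies in the interior of $I$ and
$$W(t_0-\delta,1)>W(t_0,0). \tag{11}$$

Fix a large $n$. For $r\ge r_1$, consider the path $p(\tau)=(r,t_0-\delta\tau,0,\tau)$, with $0\le\tau\le1$. At any carrier,
$$\partial_\tau\mathcal A=G(y)-\delta E\le G(y)-\delta(cm-C).$$
Since $G\le2\Lambda$, this is negative once $m$ exceeds a threshold $m_*$. The threshold depends on $n$ and $\delta$, but not on $r$.

For all sufficiently large $r$, every solution with $m\le m_*$ satisfies $y\le C_2\sqrt m$, where **$C_2$ is independent of $n$**. Indeed, take $C_2=C\|\eta\|_{C^1}+1$, with $C$ from Lemma 2. A sequence of counterexamples would contradict that lemma for $\xi=\eta$, because $\sum w_i\int_{\gamma_i}\eta\le0$.

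We have $G(y)\le\max(y,0)$. So for such $r$, every carrier on the path satisfies
$$\partial_\tau\mathcal A\le\sup_{m\ge0}\big(C_2\sqrt m-\delta cm+\delta C\big)=:C_\delta ,$$
and $C_\delta$ is independent of $n$. Lemma 5 and Proposition 6 now give
$$n\big(W(t_0-\delta,1)-W(t_0,0)\big)\le C_\delta+O(n^{13/16}).$$
This contradicts (11) as $n\to\infty$.

**(b)** Take $\eta=0$. Fix $I'$ and a large $n$. For integers $r\ge r_1$, let $e_r(t)$ be the minimum of $E$ over carriers at $(r,t,0,0)$. This function is lower semicontinuous and at least $-C$.

Lemma 5 and Proposition 6 give $\int_{I'}e_r\,dt\le Cn$. By Fatou's lemma, $\liminf_re_r(t)<\infty$ for almost every $t\in I'$. For such $t$, there are carriers with $r\to\infty$ and $m\to m_\infty<\infty$.

Suppose that $\omega_{t,0}$ has no closed orbit. Lemmas 1 and 2, with $\xi=\lambda_t$, give $cm_\infty-C\le C\sqrt{m_\infty}$. So $m_\infty\le C$, independently of $n$.

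In the nonexact case, this contradicts $n\le Cm$. In the exact case, (6) and (10) give $\limsup u\le Cm_\infty\le C$ along the sequence, whereas Proposition 6 gives $u\ge cn$. This is again a contradiction. ∎

## 6. Proofs of Theorems A, B and C

### Theorem C

Normalise $H|_Y=0$. Choose a vector field $\nu$ near $Y$ with $dH(\nu)=1$. Its flow identifies a neighbourhood of $Y$ with $Y\times I$, in such a way that
$$H=t,\qquad\Omega=\omega_t+dt\wedge\lambda_t .$$
Closedness of $\Omega$ gives $\partial_t\omega_t=d\lambda_t$. Nondegeneracy gives $\lambda_t\wedge\omega_t>0$, for a suitable orientation of $Y$. Apply Theorem D(b) with $\omega_*=\omega_0$ and $\theta_t=\int_0^t\lambda_\tau\, d\tau$. ∎

### Theorem A

Choose Darboux flow-box coordinates near $x$, inside $\mathcal N$, with $H=t$ and $\Omega=dx_1\wedge dx_2+dt\wedge dz$. In the construction above, take $\nu=\partial_t$ in this box.

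Let $\phi(x_1,x_2,z)\ge0$ be a nonzero $C^\infty$-small bump function supported near $x$, and put $\eta=\phi\,dz$. Then
$$\int\eta\wedge(2\omega_0+d\eta)=2\int\phi\,dz\wedge dx_1\wedge dx_2>0 .$$
By Theorem D(a), some form $\omega_t+s\,d\eta$, with $|t|$ as small as we wish, has a closed orbit meeting $\operatorname{supp}\phi$.

This form is the pullback of $\Omega$ to the graph of $t+s\phi$. That graph is a regular level of $H-s\chi(H)\phi$ in the collar, where $\chi$ is a fixed cutoff with small support, equal to $1$ near $0$.

Shrinking $\phi$, its support and $I$, we obtain Hamiltonians converging to $H$, with nonconstant periodic orbits through points $x_j\to x$. Compose them with Hamiltonian diffeomorphisms that are supported in $\mathcal N$, send $x$ to $x_j$, and converge to the identity. ∎

### Theorem B

Call a closed orbit *nondegenerate* if its linearised return map does not have eigenvalue $1$. Such orbits persist under perturbation. Any simple closed orbit can be made nondegenerate without moving it. To do so, add $d(\phi\,dz)$ in a flow box, where $\phi$ is small, $\phi$ and $d\phi$ vanish along the orbit, and the transverse Hessian is generic. As above, this can be realised by a small change of Hamiltonian.

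**(1)** Let $\mathcal N\subset M$ be a small ball. The proper Hamiltonians with a nondegenerate periodic orbit meeting $\mathcal N$ form an open set. This set is also dense. Indeed, first make $H$ nonconstant on $\mathcal N$. Then choose a regular level meeting $\mathcal N$ by Sard's theorem, apply Theorem A, and make the orbit nondegenerate. Intersect these sets over a countable base of balls.

**(2) and (3)** Let $\mathcal B$ be one of the spaces in (3), or the space of small graphs over a fixed rational hypersurface. Each $b\in\mathcal B$ defines a Hamiltonian structure $\omega_b$ on a fixed manifold $Y$, and the rational ones are dense in $\mathcal B$.

Every small exact perturbation of $\omega_b$ equals $\omega_{b'}$ for some nearby $b'$, up to a diffeomorphism close to the identity. For vector fields this is immediate. For hypersurfaces, extend a small primitive of the perturbation to $M$ and apply Moser's argument.

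For a 1-form $\xi$, define two open sets:
$$\mathcal P_\xi=\Big\{b:\int_Y\xi\wedge\omega_b>0\Big\},$$
$$\mathcal O_\xi=\Big\{b:\ \omega_b\text{ has a nondegenerate closed orbit }\gamma\text{ with }\int_\gamma\xi>0\Big\}.$$

We claim that $\mathcal P_\xi\subset\overline{\mathcal O_\xi}$. Let $b\in\mathcal P_\xi$ be rational. Choose $\lambda$ with $\lambda\wedge\omega_b>0$, and $\delta>0$ with $\int(\xi-\delta\lambda)\wedge\omega_b>0$. Apply Theorem D(a) with
$$\omega_*=\omega_b,\qquad\theta_t=t\lambda,\qquad\eta=\varepsilon(\xi-\delta\lambda),\qquad I=[-\varepsilon,\varepsilon].$$
We obtain arbitrarily small exact perturbations of $\omega_b$ with a closed orbit $\gamma$ satisfying
$$\int_\gamma\xi>\delta\int_\gamma\lambda\ge c\,\delta\operatorname{length}(\gamma),$$
where $c$ is independent of $\varepsilon$. Because of this margin, $\int_\gamma\xi$ stays positive under diffeomorphisms close to the identity. Making $\gamma$ nondegenerate proves the claim.

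Let $\xi$ range over a countable $C^0$-dense set of smooth 1-forms. Take $b$ outside the meagre set $\bigcup_\xi\partial\mathcal O_\xi$. Then $b\in\mathcal P_\xi$ implies $b\in\mathcal O_\xi$.

Fix a volume form of total volume one, and let $X$ be the field of $\omega_b$. Suppose that $\mathrm{vol}$ is not in the weakly closed convex hull of the invariant probability measures on closed orbits. By Hahn–Banach, there is a continuous function $\phi$ with $\int\phi\,\mathrm{vol}>1$ whose average on every closed orbit is less than $-1$. Choose $\xi$ in our countable set with $|\xi(X)-\phi|<1$. Then $b\in\mathcal P_\xi\setminus\mathcal O_\xi$, a contradiction.

So $\mathrm{vol}$ is a weak limit of convex combinations of closed orbit measures. Testing on the functions $\xi(X)$ gives equidistribution. Countably many spaces of graphs cover the space of rational hypersurfaces, so (2) and (3) follow. ∎
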